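\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarkintro}{Remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\FB}{\mathrm{(FB)}}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\claim}[2]{\par\medskip\noindent\underline{Claim #1}: \emph{#2}\par\medskip\noindent}

\begin{document}

\title[Fixed points on buildings and CAT(0) complexes]{A fixed point theorem for locally compact groups acting on buildings, and a torsion group acting properly on a CAT(0) complex}
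\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an almost connected locally compact group acting with measurable stabilisers has a fixed point, both on buildings of at most countable rank and on $\CAT(0)$ complexes with finitely many shapes. This settles a conjecture of Marquis. The underlying local-to-global principle fails with infinitely many shapes: we construct an infinite $2$-generated torsion group acting properly on a locally finite $3$-dimensional $\CAT(0)$ complex. This disproves a conjecture of Norin, Osajda and Przytycki in the lowest possible dimension.
\end{abstract}

\maketitle

\section{Introduction}

Following Marquis \cite{Mar}, a locally compact group $G$ has {\bf property $\FB$} if each of its measurable actions on a building of finite rank stabilises a spherical residue. Actions on buildings are type-preserving, and {\bf measurable} means that every spherical residue has a Haar measurable stabiliser. The main theorem of \cite{Mar} gives property $\FB$ when $G$ is {\bf almost connected}, meaning that $G/G^0$ is compact, and is moreover a product of finitely many abelian subgroups. Conjecture~1 of \cite{Mar} predicts that the second hypothesis is superfluous.

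We prove this for a larger class of spaces. A {\bf tame complex} is a piecewise Euclidean $\CAT(0)$ polyhedral complex with finitely many isometry types of cells. Actions on complexes are by cellular isometries, and are {\bf measurable} if the cell stabilisers are. A group, or an element, is {\bf elliptic} if it fixes a point of the complex or, in a building, stabilises a spherical residue (one with finite Weyl group). A group is {\bf locally elliptic} if all its elements are elliptic.

\begin{thmintro}\label{A}
Let $X$ be a building of finite or countable rank, or a tame complex. Then every almost connected locally compact group acting measurably on $X$ is elliptic. In particular, all such groups have property $\FB$.
\end{thmintro}

This follows from a statement involving no measurability.

\begin{thmintro}\label{B}
Let a group $G$ act on a space $X$ as in Theorem~\ref{A}. Assume that $G$ is locally elliptic, which is automatic if $G$ is an almost connected locally compact group. Then $G$ is the union of an increasing sequence of elliptic subgroups. If $X$ is a tame complex, then $G$ fixes a point of $X\cup\partial X$.
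\end{thmintro}

Davis realisations of buildings of finite rank are tame \cite{Dav}, so the last assertion contains Conjecture~2 of \cite{Mar}. We also obtain the following, stated in \cite{Mar} for Lie groups.

\begin{corintro}\label{C}
Let $\phi$ be a homomorphism from an almost connected locally compact group to a Kac--Moody group over a field. If the preimages of the finite type parabolic subgroups are measurable, then the image of $\phi$ lies in a finite type parabolic subgroup of each sign.
\end{corintro}

The two conjectures were known for trees \cite{Mar}, in dimension two \cite{NOP,SST}, and for Euclidean buildings of classical type \cite{HO}. The closest earlier work is a recent preprint of Schillewaert \cite{Sch}, which builds on Hou--Izeki--Ji--Karlsson--Wu \cite{HIJKW}. It proves a local-to-global theorem under a displacement inequality, and verifies that inequality for Euclidean buildings and cube complexes, among others. Theorems~\ref{A} and~\ref{B} depend on his theorem. We verify the inequality for every tame complex, and for arbitrary sets of isometries in place of single ones. The version for sets yields the countable exhaustion and lets us treat infinite rank.

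One would like to replace tameness in Theorem~\ref{B} by finite dimension. Haettel and Osajda \cite{HO} conjecture that a finitely generated locally elliptic group acting on any finite-dimensional $\CAT(0)$ complex is elliptic. For torsion groups this is the conjecture of Norin, Osajda and Przytycki \cite[Conjecture~1.5]{NOP}. Both are false.

\begin{thmintro}\label{D}
For every odd prime $p$, there is an infinite $2$-generated $p$-group acting properly by simplicial isometries on a complete, locally finite, piecewise Euclidean $\CAT(0)$ simplicial complex of dimension $3$.
\end{thmintro}

\begin{corintro}\label{E}
The same group acts by isometries on a complete $\CAT(0)$ space $Z$ of geometric dimension $2$ with no fixed point in $Z\cup\partial Z$.
\end{corintro}

\begin{remarkintro}
Both dimensions are optimal, by \cite[Theorem~1.1]{NOP} and because finitely generated torsion groups fix points in $\RR$-trees \cite{MS}. The group necessarily has unbounded exponent \cite[Theorem~1.2]{HIJKW}.
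\end{remarkintro}

\begin{remarkintro}
Theorem~\ref{A} fails in rank $2^{\aleph_0}$. Indeed, an $\mathbf F_2$-basis makes the compact group $(\ZZ/2\ZZ)^{\NN}$ a Coxeter group of that rank, and the spherical residues of its thin building have finite stabilisers. Under the continuum hypothesis, the range of ranks in Theorem~\ref{A} is therefore exact. We do not know whether Theorem~\ref{A}, unlike Theorem~\ref{B}, extends to all finite-dimensional $\CAT(0)$ complexes.
\end{remarkintro}

\subsection*{Conventions}
We use \cite{BH} for $\CAT(\kappa)$ geometry. The fixed set of a set $S$ of isometries of $X$ is $X^S$. A closed geodesic is a closed local geodesic. The {\bf angle} of a path at a vertex is the distance between its two directions in the path metric of the link, so it may exceed $\pi$ or be infinite.

\section{Property $\FB$}

\subsection*{Displacement and fixed sets}
We use the following result.

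\begin{theorem}[{\cite[Theorem~A]{Sch}}]\label{Sch}
Let $G$ act by isometries on a complete $\CAT(0)$ space $X$ of finite geometric dimension. Assume that each $g\in G$ fixes a point, and that there is a constant $C$ with $d(x,X^g)\le C\,d(x,gx)$ for all $g\in G$ and $x\in X$. Then $G$ fixes a point of $X\cup\partial X$, and a point of $X$ if $G$ is finitely generated.
\end{theorem}

Tame complexes are complete and have finite geometric dimension. In the next proof, the passage to a link is as in the tangent cone criterion of \cite{Sch}.

\begin{lemma}\label{gap}
For each tame complex $X$ there is a constant $C$ such that every set $S$ of cellular isometries with $X^S\ne\emptyset$ satisfies
\[d(x,X^S)\le C\sup_{s\in S}d(x,sx)\qquad\text{for all }x\in X.\]
\end{lemma}

\begin{proof}
Subdivide $X$ barycentrically. The vertices now have invariant types, which are distinct within each simplex. Let $x\notin X^S$, let $y$ be its projection to $X^S$, and let $\sigma$ be the simplex whose interior contains $y$. Then $\sigma\subseteq X^S$. The direction $\xi$ of $[y,x]$ makes an angle at least $\pi/2$ with every direction into $X^S$. In particular it lies in the link $L$ of $\sigma$.

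Each point of $L$ is a non-negative combination $\sum\lambda_vv$ of the vertices of a simplex of $L$, viewed as unit vectors. The functions $\lambda_v$, extended by zero, are $K$-Lipschitz for some $K\ge1$ depending only on the shapes of $X$. Put $D=\dim X$. As $\sum\lambda_v(\xi)\langle v,\xi\rangle=1$, some $v$ satisfies $\langle v,\xi\rangle>0$ and $\lambda_v(\xi)\ge1/D$. The first inequality shows that $sv\ne v$ for some $s\in S$. The support of $s\xi$ contains $sv$, which has the type of $v$, so $\lambda_v(s\xi)=0$. Hence $\angle_y(x,sx)\ge\alpha:=1/(KD)$, and $d(x,sx)\ge2\sin(\alpha/2)\,d(x,y)$.
\end{proof}

\begin{lemma}\label{bounded}
Let $H=\langle S\rangle$ be a locally elliptic group acting on a tame complex $X$. If $r=\sup_{s\in S}d(o,so)$ is finite for some $o\in X$, then $H$ is elliptic.
\end{lemma}

\begin{proof}
For finite $F\subseteq S$, Theorem~\ref{Sch} and Lemma~\ref{gap} give $X^F\ne\emptyset$. By Lemma~\ref{gap} again, $X^F$ meets the closed ball of radius $Cr$ about $o$. Finally, a filtering family of non-empty bounded closed convex sets in a complete $\CAT(0)$ space has a common point, since the projections of $o$ form a Cauchy net.
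\end{proof}

\subsection*{Translation lengths}
Let $\Delta$ be a building with set of types $I$ and base chamber $c$. For finite $J\subseteq I$, the $J$-residue $\Delta_J$ of $c$ is a building of finite rank, stabilised by every automorphism that maps $c$ into it. So each finitely generated group stabilises some $\Delta_J$. A group stabilising $\Delta_J$ is elliptic if and only if it has bounded orbits, if and only if it fixes a point of the Davis realisation of $\Delta_J$.

Put $\tau(g)=\lim d(o,g^no)/n$, using the $\CAT(0)$ metric for a tame complex and the gallery metric for a building. Then $\tau(g^n)=|n|\tau(g)$, and $\tau(gh)\le\tau(g)+\tau(h)$ when $g$ and $h$ commute.

\begin{lemma}\label{tau}
For $X$ as in Theorem~\ref{A}, the function $\tau$ is bounded away from $0$ on non-elliptic elements.
\end{lemma}

\begin{proof}
Cellular isometries of a tame complex are semisimple, and their translation lengths form a discrete set \cite{Bri}. In a building, a non-elliptic $g$ therefore has an axis $\gamma$ in the Davis realisation of some $\Delta_J$. Call $y\in\gamma$ a \emph{crossing} if no chamber contains a neighbourhood of $y$ in $\gamma$.

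Near a point of a wall, an apartment is the product of the wall and an interval. So a geodesic segment whose interior meets a wall either lies in it or crosses it exactly once. Thus, in any apartment containing a segment of $\gamma$, the crossings interior to the segment are the points where it crosses a wall. Crossings exist because chambers are bounded, and they form a $g$-invariant set. If a chamber $c'$ meets $\gamma$, it follows that at least $n-1$ walls separate $c'$ from $g^nc'$. Hence $\tau(g)\ge1$.
\end{proof}

\subsection*{Almost connected groups}
For compact groups acting on tame complexes, the next lemma is due to Caprace and Marquis \cite[Theorem~2.5]{CM}.

\begin{lemma}\label{locell}
An almost connected locally compact group $G$ acting on a space $X$ as in Theorem~\ref{A} is locally elliptic.
\end{lemma}

\begin{proof}
We begin with two sources of elliptic elements.
\claim{1}{Elements of one-parameter subgroups and of compact subgroups are elliptic.}
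The former have roots of all orders, so Lemma~\ref{tau} applies. For $g$ in a compact subgroup we use a device of Dudley \cite{Dud}. By compactness there are $x_k\in\overline{\langle g\rangle}$ with $x_k=g\,x_{k+1}^{k+1}$ for all $k\ge1$. Then $\tau(x_{k+1})\le(\tau(x_k)+\tau(g))/(k+1)$, so $\tau(x_k)\to0$. By Lemma~\ref{tau}, $\tau(x_k)=0$ for large $k$, whence $\tau(g)=0$.

\claim{2}{If $a$ lies in a locally elliptic normal subgroup and $h$ is elliptic, then $ah$ is elliptic.}
Passing to a residue stabilised by $a$ and $h$, we may work in a tame complex. Let $h$ fix $o$. The elements $h^iah^{-i}$, $i\in\ZZ$, all move $o$ equally far, so they have a common fixed point by Lemma~\ref{bounded}. Their fixed set is $h$-invariant, and the projection of $o$ to it is fixed by $a$ and $h$.

\medskip
There is a compact normal subgroup $N$ such that $L=G/N$ is a Lie group with finitely many components, and one-parameter subgroups of $L$ lift to $G$ \cite[\S\S4.6, 4.15]{MZ}. By the claims, ellipticity of $g\in G$ depends only on its image in $L$, and $\exp(\Lie L)$ consists of elliptic elements.

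Let $R_0$ be the solvable radical of $L^0$ and $R_{i+1}=\overline{[R_i,R_i]}$. Since $R_i=R_{i+1}\exp(\Lie R_i)$, descending induction and Claim~2 show that $R_0$ is locally elliptic. The centre of a connected Lie group consists of exponentials \cite[XVI.1.2]{Hoc}, so the preimage $Q$ of the centre of $L^0/R_0$ is locally elliptic too. Now $L^0/Q$ is the identity component of a real algebraic group. In such a group the Zariski closure of a cyclic subgroup is abelian with finitely many components. Hence every element of $L$ has a positive power in $Q\exp(\Lie L)$, and is elliptic by Claim~2.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{B}]
Almost connected groups are locally elliptic by Lemma~\ref{locell}. For a tame complex, put $G_n=\langle g\mid d(o,go)\le n\rangle$. For a building, exhaust $I$ by increasing finite sets $J_n$ and put $G_n=\langle g\mid gc\in\Delta_{J_n},\ d(c,gc)\le n\rangle$. These subgroups increase to $G$, and are elliptic by Lemma~\ref{bounded}. The last assertion follows from Theorem~\ref{Sch} and Lemma~\ref{gap}.
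\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{A} and Corollary~\ref{C}]
We conclude as in \cite{Mar}. By Theorem~\ref{B}, countably many stabilisers of cells or spherical residues cover $G$. One of them has positive measure. It is open by the Steinhaus--Weil theorem, and so has finite index. Thus $G$ has bounded orbits, and in the case of a building it stabilises some $\Delta_J$. The Bruhat--Tits fixed point theorem finishes the proof. For the corollary, apply this to the two buildings of the Kac--Moody group.
\end{proof}

\section{Towers}\label{towers}

The group of Theorem~\ref{D} is obtained from a free group by killing a large power of each element in turn. Doing this by coning off axes is an idea of Gromov \cite{Gro}. Each step will require us to subdivide and perturb a $2$-complex. We use a third dimension to make successive changes at increasing heights, so that the limit is still a complex. Fix an odd prime $p$.

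\subsection*{Strict complexes}
A finite piecewise spherical complex is {\bf strictly large} if it is locally $\CAT(1)$ and has no closed geodesic of length $\le2\pi$. It is then $\CAT(1)$. A locally finite piecewise Euclidean complex of dimension $\le3$ is {\bf strict} if the links of its vertices and edges are strictly large; this is the ``extra large'' condition of \cite{CD}. Its vertex links are locally $\CAT(1)$ as soon as its edge links have girth $\ge2\pi$. In the link of a vertex $v$, we write $x$ for the direction of an edge $vx$.

We need a variant of Moussong's semicontinuity of the girth \cite{Mou}.

\begin{lemma}\label{limit}
Let $\Sigma_n$ and $\Sigma$ be finite piecewise spherical simplicial complexes, with $\Sigma_n$ locally $\CAT(1)$ but not strictly large. Assume one of the following:
\begin{itemize}
\item[(1)] They have the same underlying complex, and the edge lengths of $\Sigma_n$ converge to those of $\Sigma$.
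\item[(2)] $\Sigma_n$ is obtained from $\Sigma$ by attaching triangles whose diameters tend to $0$, each along two segments issuing from a fixed vertex $o$.
\end{itemize}
Then, along a subsequence, there are closed geodesics of $\Sigma_n$ of length $\le2\pi$ converging to a closed geodesic of $\Sigma$.
\end{lemma}

\begin{proof}
Each $\Sigma_n$ contains an isometrically embedded circle of length $\le2\pi$ \cite[II.4.16, II.1.4]{BH}. Distances in $\Sigma_n$ converge uniformly to those in $\Sigma$, so it suffices to bound the lengths of these circles from below.

A union of spherical simplices of diameter $<\pi/2$ with a common vertex contains no closed geodesic. Indeed, at a point farthest from that vertex, both directions of the geodesic would make an angle $<\pi/2$ with the direction to the vertex. Apply this to the stars of a fixed fine subdivision, adding the attached triangles to the star of $o$ in case (2). These stars cover $\Sigma_n$ with a uniform Lebesgue number, which gives the bound.
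\end{proof}

\subsection*{Definition of towers}
Let $B$ be a simply connected piecewise Euclidean simplicial complex of dimension $\le3$. Let $X$ be a connected one of dimension $\le2$, not a point, with a {\bf height} function $h\colon X\to\RR$ that is affine on simplices. Suppose that the graph of $h$ in $X\times\RR$ is identified, isometrically on each simplex, with a full subcomplex of $B$, called the {\bf top}. Put
\[Y=B\cup\{(x,t)\in X\times\RR\mid t\ge h(x)\}.\]
We regard the half-infinite prisms as simplices with a common ideal vertex $\infty$, and declare the ``length'' of a vertical edge $v\infty$ to be $-h(v)$. The shape of every simplex then depends smoothly on its edge lengths.

We call $Y$ a {\bf $G$-tower} with {\bf cross-section} $X$ if it is locally finite and strict, and $G$ acts on all these data so that:
\begin{itemize}
\item there are finitely many orbits of simplices;
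\item adjacent vertices lie in distinct orbits;
\item the vertex stabilisers in $B$ are finite $p$-groups;
\item $G$ acts freely on the edges of $X$.
\end{itemize}
A tower is $\CAT(0)$. So is $X$, because a high horizontal slice of $Y$ is connected and locally convex. The vertex links of $X$ are the links of the vertical edges, so $X$ is strict. Finite subgroups of $G$ fix vertices, so they are $p$-groups. All operations below are performed $G$-equivariantly.

\subsection*{Subdividing an edge}
Let $uv$ be an edge of the top or a vertical edge, and subdivide $Y$ at an interior point $w$ of $uv$. No simplex contains two translates of $uv$. For each old triangle $uvx$, let $\nu_x$ be its inward unit normal along $uv$. Give $wu$, $wv$ and $wx$ the lengths they have when $w$ is moved to $w+\eps\nu_x$ in that triangle. The first two do not depend on $x$. Keep all other lengths, and call the result $Y_{w,\eps}$.

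\begin{lemma}\label{subdiv}
$Y_{w,\eps}$ is a $G$-tower for all small $\eps>0$, uniformly for $w$ in a compact subset of the open edge.
\end{lemma}

\begin{proof}
Only strictness needs proof. Suppose it fails along a sequence with $\eps\to0$ and $w$ convergent. Let $\Lambda$ be the old link of $uv$, and $\Sigma$ the new link of $w$. Then $\Sigma$ consists of a \emph{meridian} $m_x=[u,x]\cup[x,v]$ for each vertex $x$ of $\Lambda$, and a quadrilateral $q_{xy}=uxy\cup vxy$ for each edge $xy$ of $\Lambda$. Meridians have length $>\pi$, and $\Sigma$ converges to the spherical suspension of $\Lambda$.

In an old simplex $uvxy$, moving $w$ by $\eps(\nu_x+\nu_y)/(1+\langle\nu_x,\nu_y\rangle)$ produces the prescribed lengths up to $O(\eps^2)$. We may therefore draw $q_{xy}$ on the unit sphere of $\RR^3$, within $O(\eps)$ of its unperturbed position, so that
\begin{equation}\label{uv}
u+v=-\kappa\eps(\nu_x+\nu_y)+O(\eps^2),
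\end{equation}
where $\kappa$ has a positive limit. Hence $0$ is interior to the convex hull of $u,v,x,y$. The four triangles they span tile the sphere, so $q_{xy}$ has angles $>\pi$ at $x$ and $y$.

Thus the link of the new edge $wx$ consists of two points joined by arcs of length $>\pi$, and is strictly large. The other edge links are small perturbations of old ones. So all vertex links are locally $\CAT(1)$, and those of old vertices are strictly large by Lemma~\ref{limit}. The failure therefore occurs at $w$. Lemma~\ref{limit} gives closed geodesics $c\subseteq\Sigma$ of length $\le2\pi$ converging to a closed geodesic $c_0$ of the suspension.

\claim{1}{A local geodesic in $q_{xy}$ of length $\le\pi$ with both ends on $m_x$ lies in $m_x$.}
Otherwise we may assume that it meets $m_x$ only in its ends $a,b$. If it is an arc of a great circle, it lies in the convex triangle $uxv$. This is impossible, as that triangle meets $q_{xy}$ only in $m_x$. So it is $[a,y]\cup[y,b]$, with $a\in[u,x]$, $b\in[x,v]$ and angle $\ge\pi$ at $y$.

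This angle is $\pi+O(\eps)$ for $(a,b)=(u,v)$, and decreases at a definite rate as $a$ and $b$ slide towards $x$. So $a,b$ are within $O(\eps)$ of $u,v$, and \eqref{uv} gives
\[a+b=-\kappa\eps(\lambda\nu_x+\nu_y)+O(\eps^2)\qquad\text{with }\lambda\le1.\]
We may take $\lambda\ge0$, since the angle reaches $\pi$ when $\det(a,b,y)=0$, that is, when $\lambda=O(\eps)$. As $|\langle\nu_x,\nu_y\rangle|<1$, we get $\langle a+b,y\rangle<0$. This says that $|ay|+|yb|>\pi$, a contradiction.

\claim{2}{The geodesic $c$ avoids $u$ and $v$.}
Suppose $u\in c$, and cut $c$ into two halves issuing from $u$. Since $u$ lies on every meridian, Claim~1 shows that each half either lies in a meridian, or lies in one quadrilateral and ends in its interior. The halves have the same endpoint, so they lie in a common meridian or quadrilateral. Their angle at $u$ is then $<\pi$, which is absurd. The same argument applies to $v$.

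\claim{3}{The loop $c$ is null-homotopic in $\Sigma\setminus\{u,v\}\cong\Lambda\times(0,1)$.}
The suspension is $\CAT(1)$, so $c_0$ has length $2\pi$. If it avoided the poles, it would project to a closed geodesic of length $2\pi$ in $\Lambda$. So it consists of two semicircles joining the poles. Cut $c$ into two arcs in small conical neighbourhoods of $u$ and $v$, and two arcs converging to parts of these semicircles. The first two subtend angles $<\pi$ at the poles. The projections of the other two to $\Lambda$ shrink to points. So the projection of $c$ is homotopic to a loop of length $\le2\pi+o(1)$, which is less than the girth of $\Lambda$.

\medskip
Lift $c$ to $\widetilde\Lambda\times(0,1)$, and take the smallest subtree of $\widetilde\Lambda$ over which it lies. This has at least two edges, since $c_0$ lies in no lune of angle $<\pi$. By Claim~1, each of two leaves accounts for an arc of $c$ of length $>\pi$, and these arcs have disjoint interiors. This contradiction proves the lemma.
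\end{proof}

\begin{remark}\label{effect}
Subdividing a vertical edge {\bf raises} an orbit of vertices of $X$ to any prescribed greater height, and changes the metric of $X$ arbitrarily little.

Subdividing a top edge $uv$ replaces each triangle $\sigma=uvx$ of $X$ by $uwx\cup wvx$. Up to $O(\eps^2)$, their shapes are obtained by keeping $u,v,x$ fixed and moving $w$ by $O(\eps)$ into $\sigma$, to distance $c_\sigma\eps$ from $uv$. Here $c_\sigma>0$ is independent of $w$, because the vector $\nu_x+\nu_\infty$ is independent of $w$ and points into the prism over $\sigma$.
\end{remark}

\subsection*{Attaching triangles}
Fix a $G$-tower. A $G$-complex is {\bf attainable} if it is the cross-section of a $G$-tower obtained from the given one by finitely many subdivisions as above and attachments of prisms over new triangles. It is {\bf approximable} if its edge lengths are limits of those of attainable metrics on the same simplicial $G$-complex. Simplices are always non-degenerate. Approximable complexes are $\CAT(0)$. By Lemma~\ref{subdiv}, they remain approximable when an orbit of edges is subdivided with no change of metric.

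\begin{lemma}\label{expand}
Let $Z$ be approximable. Let $Z'$ be obtained by attaching an orbit of triangles $avb$, either along $av$ with $b$ new, or along $av\cup vb$ with $ab$ new. Assume that $Z'$ is a $\CAT(0)$ simplicial complex, that its adjacent vertices lie in distinct orbits, and that $G$ acts freely on the new simplices. Then $Z'$ is approximable.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and take an attainable $X$ close to $Z$. Attach the triangles to $X$, with the angle at $v$ increased by $\eta$. Every new cycle in a link contains a lengthened arc. So the result $X'$ is strict if $X$ is close enough to $Z$.

Attach the corresponding prisms to the tower of $X$. The links of the vertical edges are the vertex links of $X'$, and the other edge links acquire no cycles. Attaching a spherical triangle along one side creates no closed geodesic. So only the link $\Sigma$ of $v$, in the second case, needs attention.

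Before attaching the prisms, raise $a$ and $b$ to height $R$, at first with $\eps=0$. The triangles $a\infty b$ attached to $\Sigma$ shrink to $\infty$ as $R$ grows. By Lemma~\ref{limit}(2), the new link is strictly large for some $R$. By Lemma~\ref{limit}(1), it remains so when the two raisings are performed with small positive parameters. We then have a tower with cross-section arbitrarily close to $X'$.
\end{proof}

\subsection*{Coning off an axis}

\begin{lemma}\label{cap}
Let $\gamma$ be an axis of $g\in G$ in the cross-section of a $G$-tower. Assume that $\gamma$ is an edge path with all angles $>\pi$, and that the lines $f\gamma$, for $f\in G/\langle g\rangle$, are pairwise disjoint. Then for every large power $n$ of $p$, raising vertices, coning off these lines and dividing by $\langle\!\langle g^n\rangle\!\rangle$ yields a tower for $G'=G/\langle\!\langle g^n\rangle\!\rangle$. The quotient map is an isomorphism on the stars and stabilisers of all vertices other than the apexes.
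\end{lemma}

\begin{proof}
Raise all vertices to a common height $T$, keeping the angles of $\gamma$ above $\pi$. Cone off each line $f\gamma$ using isosceles triangles with legs of length $R$. Attach the products of these cones with $[T,\infty)$, and call the resulting simply connected complex $Y^+$.

Let $v$ be a vertex of $\gamma$, with neighbours $a,b$ on $\gamma$ and old link $\Sigma$. For large $R$, the edges at $v$ have strictly large links. As $R\to\infty$, the link of $v$ converges to the union of $\Sigma$ and a lune of angle $\pi/2$, attached along the geodesic $m=[a,\infty]\cup[\infty,b]$ of length $\pi$. Suppose that this union has a closed geodesic of length $\le2\pi$. It must run through the lune from $a$ to $b$, and return along a geodesic $m'\ne m$ of $\Sigma$ of length $\pi$. Let $y\ne\infty$ be the midpoint of $m'$. If $d_\Sigma(\infty,y)=\pi$, then $m\cup m'$ is a closed geodesic of $\Sigma$ of length $2\pi$. Otherwise the triangles $a\infty y$ and $b\infty y$ have comparison angles $\pi/2$ at $\infty$, so $\gamma$ has angle $\le\pi$ at $v$. Both are impossible. By Lemma~\ref{limit}, we may fix $R$ so that all links away from the apexes are strictly large.

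In the complex of groups of the $G$-action on $Y^+$, the apex and its vertical edge carry $\langle g\rangle$. The other cells at the apex carry the trivial group. Replace $\langle g\rangle$ by $\langle g\rangle/\langle g^n\rangle$, so that the fundamental group becomes $G'$. For large $n$, the link of the apex in the local development is the spherical cone of radius $\pi/2$ over a circle of length $>2\pi$. Its closed geodesics lie in that circle, so it is strictly large.

A finite non-positively curved complex of groups is developable \cite[III.$\mathcal C$.4.17]{BH}. We apply this after truncating the prisms at height $T+1$. The simply connected development, with its prisms restored, is $Y^+/\langle\!\langle g^n\rangle\!\rangle$ and has the stated properties.
\end{proof}

\section{Axes, and the proof of Theorem~\ref{D} concluded}

Fix a $G$-tower and an element $g\in G$ of infinite order. Since $G$ acts properly and cocompactly on every attainable complex, $g$ has axes there. We now arrange the hypotheses of Lemma~\ref{cap}.

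\begin{lemma}\label{slack}
In some attainable complex, an axis of $g$ has angle $>\pi$ at a vertex.
\end{lemma}

\begin{proof}
Suppose that in all attainable complexes, all axes of $g$ have angle exactly $\pi$ at each vertex they meet.

The complement of the vertices retracts to the incidence graph of edges and triangles. Push an axis off each vertex along the path of length $\pi$ joining its directions in the link; this path is unique by strictness. The resulting curve determines a $g$-invariant reduced path in the incidence graph, the \emph{gallery} of the axis. When the triangles of the gallery are laid out successively in the plane, the axis becomes a straight line meeting all edges of the gallery. So $g^2$ acts on this layout by a translation.

\claim{1}{All axes in an attainable complex have the same gallery, and it is locally constant as a function of the attainable metric.}
Near a vertex, a pushed axis projects to a path of length $\le\pi$ in the link. Such paths depend continuously on their ends and on the strict metric. So the gallery is locally constant as a function of the metric and the axis. Since $\Min(g)$ is connected, all axes share one gallery, and $\Min(g)/\langle g\rangle$ is compact. By convexity of the displacement function, points of almost minimal displacement are then close to $\Min(g)$. Hence the axes for nearby metrics are close to axes for the given one, and the claim follows.

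\claim{2}{In some attainable complex $X$, an axis $\gamma$ crosses an edge $uv$ transversally at an interior point.}
Otherwise the axis always lies in the $1$-skeleton, and is unique. Subdivide one of its edges $uv$ at $w$ with small $\eps$. The new axis is an edge path close to the old one, so it contains $uw\cup wv$. Its angle at $w$ is $>\pi$ by Remark~\ref{effect}, a contradiction.

\medskip
Normalise $|uv|=1$. Let $\Gamma$ be the gallery of $\gamma$. Let $u_1v_1=uv,\dots,u_mv_m$ be the translates of $uv$ through which $\Gamma$ passes in one period of $g^2$. Let $X_{s,\eps}$ be the cross-section obtained by subdividing $uv$ at the point $w$ with $|uw|=s$.

As $\eps\to0$, the axes of $X_{s,\eps}$ accumulate on axes of $X$. They cannot enter and leave an old triangle through the two halves of one subdivided edge, because the angle at $w$ is reflex. So for small $\eps$ their gallery follows $\Gamma$, and passes through exactly one of $u_iw_i$ and $w_iv_i$ for each $i$. Let $I$ and $J$ be the sets of indices of the first and second kind. By Claim~1 and Lemma~\ref{subdiv}, for each $k$ there is $\eps_k<1/k$ such that $(I,J)$ is the same for all $X_{s,\eps_k}$ with $1/k\le s\le1-1/k$. Passing to a subsequence, we make $(I,J)$ independent of $k$. By symmetry, assume $1\in I$.

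Let $k\to\infty$ and then $s\to0$. We obtain an axis $\gamma_0$ of $X$ passing through all $u_i$ with $i\in I$. It differs from $\gamma$, which misses $u_1$. In the layout of $\Gamma$ the two axes are parallel lines. So all $u_i$ with $i\in I$ lie on the same side of $\gamma$.

By Remark~\ref{effect}, for $i\in I$ the subdivision rotates the part of the layout beyond $u_iv_i$ through an angle $\eps c_i/s+O(\eps^2)$. Here $c_i>0$ is independent of $s$, and the sense of rotation is determined by the side on which $u_i$ lies. For $i\in J$ the angle is $\eps c_i/(1-s)+O(\eps^2)$. Subdivided edges that $\Gamma$ does not cross contribute $O(\eps^2)$. Since $g^2$ still acts by a translation, dividing by $\eps_k$ and letting $k\to\infty$ gives
\[\frac1s\sum_{i\in I}c_i+\frac1{1-s}\sum_{i\in J}\pm c_i=0\qquad\text{for all }s\in(0,1).\]
This is false for small $s$.
\end{proof}

\begin{lemma}\label{separate}
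After replacing $g$ by a root, the hypotheses of Lemma~\ref{cap} hold in some attainable complex.
\end{lemma}

\begin{proof}
Take the axis $\gamma$ of Lemma~\ref{slack}. Since $G$ has no involutions and acts freely off the vertices, the stabiliser of $\gamma$ is infinite cyclic. Replace $g$ by its generator. The required properties are open in the edge lengths, so it suffices to obtain them in an approximable complex.

The translates of $\gamma$ cut the triangles in finitely many orbits of chords. For each chord in turn, subdivide the edges it crosses at the crossing points. The new edges issue from the chord and do not cross it. Thus we may assume that $\gamma$ is an edge path.

Let $(a,v,b)$ be a subpath of $\gamma$ with angle $>\pi$ at $v$. Only the identity of $G$ preserves it, even up to reversal. Take a Euclidean triangle $avb$ with the given sides $av,vb$ and angle $\pi-\eta$ at $v$. Let $z$ be its barycentre, and attach a free orbit of copies of $avz\cup zvb$ along the translates of $av\cup vb$.

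Let $\delta$ be the minimum of $1$ and the lengths of the edges in the old link of $v$. That link acquires arcs of length $\pi-\eta$, joining distinct pairs of vertices at distance $>\pi$. For small $\eta$, a cycle containing one new arc has length $>2\pi$. A cycle containing two has length $\ge2\pi-2\eta+\delta$, and one containing more has length $\ge3\pi-3\eta$. The links of the other old vertices acquire only pendant edges, and the link of $z$ is an arc. So the new complex is $\CAT(0)$, and it is approximable by two applications of Lemma~\ref{expand}.

In all translates of $\gamma$, replace every subpath $f(a,v,b)$, traversed in either direction, by $f(a,z,b)$. Two such subpaths of one line share no edge, since adjacent vertices lie in distinct orbits. The angle at $z$ is $>\pi$, and the angles at $a$ and $b$ have increased. Any other angle of these lines at $v$ remains $\ge\pi$, and remains $>\pi$ if it was so before. Indeed, a path in the link between its directions that uses a new arc has length $\ge\pi-\eta+\delta$. So the new $\gamma$ is an axis of $g$ with the same number of vertices per period. Sending $z$ to $v$ maps the new lines equivariantly to the old ones, so the stabiliser of $\gamma$ is still $\langle g\rangle$.

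This move spreads angles $>\pi$ to neighbouring vertices. Repeating it, we make all angles of $\gamma$ exceed $\pi$. Now count, modulo $\langle g\rangle$, the pairs $(v,f\langle g\rangle)$ with $f\notin\langle g\rangle$ and $v$ a vertex of $\gamma\cap f\gamma$. There are finitely many, as vertex stabilisers are finite. If there is one, perform the move at an endpoint $v$ of the convex set $\gamma\cap f\gamma$. The two lines have different pairs of edges at $v$, so this coincidence disappears, and none is created. After finitely many moves the lines are disjoint.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{D}]
Let $G_0=\{f_0,f_1,\dots\}$ be free of rank two, and let $X_0$ be the barycentric subdivision of its Cayley tree. Then $Y_0=X_0\times[0,\infty)$ is a $G_0$-tower.

Suppose that a $G_k$-tower $Y_k$ is given, with bounded simplices forming $B_k$, cross-section $X_k$ and heights $\le T$. Raise all vertices to height $T+2$, and then to $T+3$. For small parameters, all simplices meeting the new top are at distance $>1$ from $B_k$, and later operations affect only that region. If the image of $f_k$ in $G_k$ has infinite order, apply Lemmas~\ref{separate} and~\ref{cap} with $n\ge2^{k+2}$. Call the resulting group and tower $G_{k+1}$ and $Y_{k+1}$. The image of $f_k$ in $G_{k+1}$ has finite order, which is a power of $p$. So $G=\varinjlim G_k$ is a $2$-generated $p$-group.

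Consider $\chi_k=\sum(-1)^{\dim\sigma}/|\mathrm{Stab}(\sigma)|$, summed over the orbits of simplices of $X_k$. We have $\chi_0=-1$. Subdivisions and the attachments of Lemma~\ref{expand} preserve this sum, and Lemma~\ref{cap} adds $1/n$. Hence $\chi_k<0$. If $G_k$ were finite, the contractibility of $X_k$ would give $\chi_k=1/|G_k|$. So every $G_k$ is infinite. Finite groups being finitely presented, $G$ is infinite as well.

Let $Y$ be the direct limit of the equivariant simplicial maps $B_k\to B_{k+1}$. It is simply connected, since each $B_k$ is. The star and stabiliser of a vertex coming from $B_k$ do not change after stage $k+1$. So $Y$ is locally finite and strict, and $G$ acts on it with finite stabilisers. A path of length $\le k$ starting in the image of $B_0$ stays in the image of $B_k$, on which $G$ acts cocompactly. Hence $Y$ is complete, and therefore $\CAT(0)$, and the action is proper. The dimension is at most $3$, and equals $3$ since Lemma~\ref{cap} attaches $3$-dimensional prisms.
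\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{E}]
Let $S$ be the basis of $G_0$. The infinite group $G_k$ acts properly and cocompactly on $X_k$, so $\inf_x\max_{s\in S}d(x,sx)$ is positive. Rescale $X_k$ to make it $1$, and choose a base point moved at most $2$ by $S$. An ultralimit $Z$ of these spaces is complete and $\CAT(0)$, of geometric dimension $\le2$ \cite[Proposition~6]{IK}. Each relation of $G$ holds in almost all $G_k$, so $G$ acts on $Z$, with $\max_{s\in S}d(z,sz)\ge1$ for all $z\in Z$.

Suppose that $G$ fixes a point of $\partial Z$. As $G$ has no non-zero homomorphism to $\RR$ and its displacement is bounded below, \cite[Lemma~2.2]{HIJKW} gives an action without fixed point on a complete $\CAT(0)$ space of smaller dimension. Such a space is an $\RR$-tree, which is impossible for a finitely generated torsion group \cite{MS}. For the same reason, $Z$ has dimension exactly $2$.
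\end{proof}

\begin{thebibliography}{HIJKW}
\bibitem[Bri]{Bri} M. R. Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CM]{CM} P.-E. Caprace and T. Marquis, \emph{Can an anisotropic reductive group admit a Tits system?}, Pure Appl. Math. Q. 7 (2011).
\bibitem[CD]{CD} R. Charney and M. Davis, \emph{The polar dual of a convex polyhedral set in hyperbolic space}, Michigan Math. J. 42 (1995).
\bibitem[Dav]{Dav} M. Davis, \emph{Buildings are CAT(0)}, in: Geometry and cohomology in group theory, Cambridge Univ. Press, 1998.
\bibitem[Dud]{Dud} R. M. Dudley, \emph{Continuity of homomorphisms}, Duke Math. J. 28 (1961).
\bibitem[Gro]{Gro} M. Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987.
\bibitem[HO]{HO} T. Haettel and D. Osajda, \emph{Locally elliptic actions, torsion groups, and nonpositively curved spaces}, arXiv:2110.12431.
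\bibitem[Hoc]{Hoc} G. Hochschild, \emph{The structure of Lie groups}, Holden-Day, 1965.
\bibitem[HIJKW]{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.
\bibitem[IK]{IK} H. Izeki and A. Karlsson, \emph{Torsion groups of subexponential growth cannot act on finite-dimensional CAT(0)-spaces without a fixed point}, preprint, 2024.
\bibitem[Mar]{Mar} T. Marquis, \emph{A fixed point theorem for Lie groups acting on buildings and applications to Kac--Moody theory}, Forum Math. 27 (2015); arXiv:1209.0890.
\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem[MS]{MS} J. Morgan and P. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).
\bibitem[Mou]{Mou} G. Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, Ohio State University, 1988.
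\bibitem[NOP]{NOP} S. Norin, D. Osajda and P. Przytycki, \emph{Torsion groups do not act on 2-dimensional CAT(0) complexes}, Duke Math. J. 171 (2022).
\bibitem[Sch]{Sch} J. Schillewaert, \emph{A local-to-global fixed point theorem for CAT(0) spaces with a uniform elliptic gap}, arXiv:2610.41468.
\bibitem[SST]{SST} J. Schillewaert, K. Struyve and A. Thomas, \emph{Fixed points for group actions on 2-dimensional affine buildings}, arXiv:2003.00681.
\end{thebibliography}

\end{document}
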